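\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\def\E{\mathbb E}\def\P{\mathbb P}\def\Z{\mathbb Z}
\def\cS{\mathcal S}\def\cQ{\mathcal Q}\def\cX{\mathcal X}\def\sH{\mathsf H}\def\sh{\mathsf h}
\def\eps{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Random-bond and diluted planar Ising model]{Onsager's exponents and conformal invariance in the random-bond and diluted planar Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the ferromagnetic Ising model on $\Z^2$ with i.i.d.\ couplings. The disorder may be arbitrarily strong, its law need not be self-dual, and bonds may be absent as long as the remaining ones percolate. We prove that the spontaneous magnetization, the correlation length and the critical two-point function have the exponents $\frac18$, $1$ and $\frac14$ of the homogeneous model. At the critical point, the quenched FK crossing probabilities converge to their conformally invariant limit. The starting point is a deterministic bound on the sum of squared influences of the edges, obtained by estimating the area of an s-embedding in Minkowski space.
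\end{abstract}

\maketitle

\section{Introduction}

The exponents computed by Onsager, Kaufman and Yang describe a perfect crystal. It is an old question whether they survive impurities, and the planar Ising model is exactly the case in which the Harris criterion \cite{H} is inconclusive. McCoy and Wu \cite{MW} made the question tractable by keeping the random couplings constant along lines. Chelkak, Hongler and Mahfouf \cite{CHM} expressed the magnetization of such a layered model through a Jacobi matrix, and related periodic layers to s-embeddings. Layered disorder is predicted to change the exponents \cite{F}. For \emph{independent} couplings, the theory initiated by Dotsenko and Dotsenko \cite{DD} and completed by Shalaev, Shankar and Ludwig \cite{Sha,Shk,Lu} predicts the opposite. According to this \emph{strong universality} conjecture, the exponents are those of the homogeneous model for every disorder strength and every dilution, and only logarithmic corrections appear.

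The rigorous results closest to this conjecture are perturbative. Mahfouf \cite{M1} proved conformal invariance in a box of size $n$ for disorder of strength $n^{-1/3-\eps}$. The preprints \cite{O1,O2} give quenched convergence of interfaces to SLE for sufficiently weak, symmetric, two-valued disorder. Gallone and Mastropietro \cite{GM} treated energy correlations for weak quasi-periodic disorder. Non-perturbative results are available for periodic couplings \cite{Ch,M2}. In this paper we prove the conjecture at the level of exponents.

Let $(J_e)$ be i.i.d.\ couplings on the edges of $\Z^2$ such that
\begin{equation}\label{law}
J_e\in\{0\}\cup[J_-,J_+],\qquad 0<J_-\le J_+<\infty,\qquad \P[J_e>0]>\tfrac12 .
\end{equation}
This includes the bond-diluted model at every density for which it has a phase transition. Let $M(\beta)=\E\langle\sigma_0\rangle^+_\beta$ and $\beta_c=\inf\{\beta:M(\beta)>0\}\in(0,\infty)$. For $\beta<\beta_c$, let $\xi(\beta)^{-1}=-\lim_n n^{-1}\log\E\langle\sigma_0\sigma_{(n,0)}\rangle_\beta$.

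\begin{theo}\label{main}
For every law satisfying \eqref{law},
\[
M(\beta)=(\beta-\beta_c)^{\frac18+o(1)},\qquad \xi(\beta)=(\beta_c-\beta)^{-1+o(1)},\qquad
\E\langle\sigma_0\sigma_x\rangle_{\beta_c}=|x|^{-\frac14+o(1)}
\]
as $\beta\downarrow\beta_c$, $\beta\uparrow\beta_c$ and $|x|\to\infty$, respectively.
\end{theo}

The proof passes through conformal invariance. A \emph{marked domain} $\Omega$ is a simply connected lattice domain, possibly with slits, whose boundary consists of four arcs that are alternately wired and free. Let $c(\Omega)$ be the correlation of the spins of the two wired arcs. This is the probability that an FK cluster joins them. Map $\Omega$ conformally onto the half-plane so that the wired arcs become $[x_1,x_2]$ and $[x_3,x_4]$, and put
$u(\Omega)=\frac{(x_2-x_1)(x_4-x_3)}{(x_3-x_1)(x_4-x_2)}$.

\begin{theo}\label{conf}
Assume \eqref{law} and let $\beta=\beta_c$. For every $\eps>0$,
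\[
\max_\Omega\Big|\,c(\Omega)-\frac{\sqrt{u(\Omega)}}{1+\sqrt{1-u(\Omega)}}\,\Big|\ \to\ 0\quad\text{in probability as }n\to\infty.
\]
The maximum is over marked domains in $[-n,n]^2$ that contain a point at distance at least $\eps n$ from the boundary, from which each arc has harmonic measure at least $\eps$.
\end{theo}

\begin{rem}
The limit is the one found by Chelkak and Smirnov \cite{CS} on isoradial graphs. It implies that the driving function of the FK interface converges to that of $\mathrm{SLE}_{16/3}$ (Section~\ref{s:arm}). We do not determine the logarithmic corrections. Theorem~\ref{irr} does show that a correction is present: the influence of the boundary of a box of size $r$ on the central edge is $o(1/r)$ on average, whereas it is of order $1/r$ without disorder.
\end{rem}

The mechanism is the following. The derivative of a crossing probability with respect to one coupling is the size of the corresponding tile in an s-embedding. The sum of the squared derivatives is therefore bounded by an area, for \emph{every} planar Ising model. If disorder were felt at infinitely many scales, these derivatives would concentrate on rare environments, and this would contradict the bound. Hence the model self-averages. The environment can then be replaced by a critical periodic one, to which discrete complex analysis applies.

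The area inequality is proved in Section~\ref{s:comb}. Section~\ref{s:rsw} derives crossing estimates from it, and Section~\ref{s:irr} proves that disorder is irrelevant. Theorems~\ref{conf} and~\ref{main} are proved in Sections~\ref{s:per} and~\ref{s:exp}.

\section{Combinatorics of the planar Ising model}\label{s:comb}

\subsection{FK representation and correlation inequalities}
Spins live on vertices. We write $t_e=\tanh\beta J_e=\tan\frac12\theta_e$ and $Z=\sum_\sigma\prod_{e=vv'}(1+t_e\sigma_v\sigma_{v'})$. An edge is \emph{deleted} if $t_e=0$ and \emph{wired} if $t_e=1$. Duality replaces $\theta_e$ by $\frac\pi2-\theta_e$. The FK measure is $\phi$, and superscripts $0,1,\zeta$ denote free, wired and general boundary conditions. We freely use the Markov property, monotonicity, the FKG inequality, and the Harris inequality for the couplings. A bar denotes the average over the couplings, and $B_r=[-r,r]^2$. Positive constants $C,\kappa$ may depend on the law and on fixed parameters, and are uniform for $\beta$ near $\beta_c$.

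For vertex sets $A,B$, let $c(A,B)$ be the probability that $A\leftrightarrow B$ when $A$ and $B$ are wired separately and nothing else is wired. Put $\pi(r,R)=c(B_r,\partial B_R)$, and let $\pi^*$ be its dual counterpart. The GHS inequality \cite{GHS} has two consequences:
\begin{gather}
A\mapsto c(A,B)\text{ is submodular, so }c(A\cup A',B)\le c(A,B)+c(A',B);\label{sub}\\
\langle\sigma_x\sigma_y\rangle_h\le\langle\sigma_x\sigma_y\rangle_0+\langle\sigma_x\rangle_h\langle\sigma_y\rangle_h\quad\text{for all fields }h\ge0.\label{ghs}
\end{gather}
If $F$ and $f_i\in[0,1]$ are increasing, then so is $\sum f_i-\prod f_i$. Under a positively associated measure we thus have
\begin{equation}\label{cover}
\textstyle\Cov(F,\prod f_i)\le\sum\Cov(F,f_i).
\end{equation}
Also $\Cov_\phi(F,f)\ge\Cov_\phi(F,\phi(f|\omega_S))$ for increasing $F,f$ and every edge set $S$.

In a graph with two terminals $x,y$ and $c=c(x,y)$, the \emph{influence} of $S$ is
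\[
w(S)=c|_{S\text{ wired}}-c|_{S\text{ deleted}}.
\]
As a function of $t_e$, $c$ has the form $(a+bt_e)/(1+\rho t_e)$ with $\rho\in[0,1]$. Hence $\partial c/\partial\theta_e$ is comparable to $w(e)$, with absolute constants.

\subsection{Fermions and the comparison principle}
An edge $e=v_0v_1$ between faces $u_0,u_1$ defines a quad with corners $c_{pq}=(v_pu_q)$. By a \emph{spinor} we mean a two-valued function of the corners that changes sign around each vertex and each face and satisfies the propagation equation
\[
X(c_{pq})=X(c_{p,1-q})\cos\theta_e+X(c_{1-p,q})\sin\theta_e ;
\]
see \cite[Section~2.3]{CHM}. For real $X$, the equation says that on each quad
\begin{equation}\label{angles}
X(c)=\re(ae^{i\alpha_c}),\qquad \alpha_c=\theta_e,\ 0,\ \theta_e-\tfrac\pi2,\ -\tfrac\pi2\quad\text{at}\quad c_{01},c_{00},c_{10},c_{11},
\end{equation}
for some $a\in\mathbb C$. So $H_X(v)-H_X(u)=X(vu)^2$ defines a function $H_X$ on vertices and faces. If $X$ has no zeros on a quad, it changes sign between the two corners at exactly one of $v_0,u_0,v_1,u_1$. The Kadanoff--Ceva correlator $X(vu)=\langle\sigma_v\mu_u\sigma_x\mu_{u_0}\rangle$ is a spinor away from its source $(xu_0)$. It is continuous in $t\in[0,1]^E$, and $|X(vu_0)|=\langle\sigma_v\sigma_x\rangle$.

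For $\theta=\theta'$, the next lemma is the comparison principle of S.~C.~Park, see \cite{Ch}.

\begin{lem}\label{comp}
Let $X,X'$ be real spinors for weights $0<\theta\le\theta'<\frac\pi2$ near a finite set $U$ of vertices and faces. Let $\partial U$ consist of the other elements of the quads incident to $U$. Then $\max_U(H_X-H_{X'})\le\max_{\partial U}(H_X-H_{X'})$.
\end{lem}

\begin{proof}
Write $H=H_X$ and $H'=H_{X'}$. If $a,b$ are the values of $|X|$ at the two corners of a quad at $v_0$, the propagation equation gives
\[
H(v_1)-H(v_0)\le\Phi_\theta(a,b):=\cot^2\theta\cdot(a^2+b^2+2ab/\cos\theta).
\]
Equality holds if $X$ weakly changes sign at $v_0$, which happens in at least one quad around $v_0$. In the same way, $H(u_0)-H(u_1)\le\Phi_{\pi/2-\theta}(a,b)$ at a face. The function $\Phi$ increases strictly in $a,b$ and decreases in $\theta$.

Suppose that all maximizers of $H-H'$ lie in $U$. If a face $u_0$ is one of them, take a quad with equality for $X'$. There $a\le a'$ and $b\le b'$, so $H'(u_0)-H'(u_1)\ge H(u_0)-H(u_1)$. This forces $a=a'$, so an adjacent vertex is a maximizer too. Hence some maximizer with the largest value of $H$ is a vertex $v_0$.

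If $X$ does not vanish around $v_0$, take a quad with equality for $X$ and $(a,b)\ne0$. Then $v_1$ is a maximizer and $H(v_1)>H(v_0)$, a contradiction. If $X$ vanishes around $v_0$, so does $X'$. All neighbors are then maximizers with the same $H$, and we repeat the argument until we reach $\partial U$.
\end{proof}

Suppose that $X$ has no zeros. A \emph{descending path} is a dual path that leaves each face through a quad in which $X$ changes sign at that face. One starts from every face, and $H_X$ decreases strictly along it.

\begin{lem}\label{barrier}
Let $\gamma$ be a single face or a descending path. Let $P$ be a primal path with both ends incident to $\gamma$, and let $U$ be the region enclosed by $P$ and $\gamma$. Let $P'\subset U$ be a connected primal set incident to $\gamma$ and not crossing it. If $H_X\le0$ on $\gamma$ and $H_X\le1$ on the quads meeting $P$, then $H_X\le c(P,P')^2$ on $P'$.
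\end{lem}

\begin{proof}
Delete the edges crossed by $\gamma$. Wire $P'$, $P$ and everything beyond $P$. Let $X'$ be the Kadanoff--Ceva spinor with source at a corner between $P$ and $\gamma$. Then $H_{X'}$ equals $0$ on $\gamma$, $1$ on $P$ and just beyond it, and $c(P,P')^2$ on $P'$, with $c$ computed after the deletion. Apply Lemma~\ref{comp}, approximating the extreme weights. The deleted edges do no harm. Their faces are not in $U$, and $X$ does not change sign at their endpoints, so the proof never uses these quads.
\end{proof}

\subsection{S-embeddings and the area inequality}
Suppose that the terminals $x,y$ lie on a common face. An auxiliary edge of weight $0$ between them splits this face into $u_0,u_1$. The other quads form a disc with boundary $(xu_0yu_1)$. Write $c=\tan\frac12\Theta$ and $\mathbf e(\alpha)=(\cos\alpha,\sin\alpha)^\top$. For a pair $\cX$ of real spinors, define a symmetric matrix function by $\sH(v)-\sH(u)=\cX\cX^\top(vu)$.

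\begin{prop}\label{area}
There is a pair $\cX$ whose values at the four boundary corners are $\pm\mathbf e(\alpha_c)$, with $\alpha_c$ as in \eqref{angles} for the angle $\Theta$. It satisfies
\begin{equation}\label{achr}
\det(\sH(p)-\sH(p'))\le0,\qquad 0\le\operatorname{tr}(\sH(p)-\sH(u_0))\le1\qquad\text{for all }p,p'.
\end{equation}
Moreover, with an absolute constant $C$,
\begin{equation}\label{areaineq}
\textstyle\sum_e\sin^2(2\theta_e)\,w(e)^2\ \le\ C\,c^2\log(2/c).
\end{equation}
\end{prop}

\begin{proof}
By continuity, we may assume that $0<\theta_e<\frac\pi2$ and that the graph with the auxiliary edge is $2$-connected. Then $\partial\Theta/\partial\theta_e>0$ for all $e$. The Kadanoff--Ceva spinors with sources $(xu_0)$ and $(yu_0)$ have absolute values $(1,c)$ at the boundary corners at $x$, and $(c,1)$ at those at $y$. Their product branches over $x$ and $y$, so it has opposite signs at the two corners at $x$, and likewise at $y$. It also has a primitive in the disc. Up to signs, the boundary values are therefore $(1,c),(1,-c),(c,-1),(-c,-1)$. A rotation and a rescaling give $\cX$.

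On the quad $e$, write $\cX(c)=M_e\mathbf e(\alpha_c)$. Let $\cX'$ correspond to other weights $\theta'$. The alternating sum of $\cX\cX'^\top$ around the quad is $M_e(I-\mathrm{Rot}(\theta_e-\theta'_e))M_e'^\top$. Summing over all quads leaves the boundary term $I-\mathrm{Rot}(\Theta-\Theta')$. Differentiating gives
\[
\det M_e=\partial\Theta/\partial\theta_e>0.
\]

Put $\cS=\sH_{11}-\sH_{22}+2i\sH_{12}$ and $\cQ=\operatorname{tr}\sH$, so that $4\det\sH=\cQ^2-|\cS|^2$. For $M_e=I$, the quad projects onto a unit rhombus with half-angle $\theta_e$ at $v_0,v_1$, and we may take $\cQ(v_p)=1$, $\cQ(u_q)=0$. Extend $\cQ$ to this rhombus as the median of
\[
1-\dist(z,\{v_0,v_1\}),\qquad \tfrac12(1-\cos\theta_e+\sin\theta_e),\qquad \dist(z,\{u_0,u_1\}).
\]
This function is $1$-Lipschitz, is linear on the sides, and is constant on a disc of radius at least $\kappa\sin2\theta_e$. In general, $\sH\mapsto M_e\sH M_e^\top$ is a Lorentz similarity with ratio $\det M_e$. So the quad $e$ spans a $1$-Lipschitz graph over a simple, positively oriented quadrilateral. The Minkowski area $\int(1-|\nabla\cQ|^2)^{1/2}$ of this graph is at least $\kappa(\sin2\theta_e\det M_e)^2$.

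The boundary of the disc is mapped onto a rhombus. By the argument principle, the quadrilaterals tile it (cf.\ \cite{KLRR}). Since the rhombus is convex, $\cQ$ is $1$-Lipschitz on it, which gives \eqref{achr}.

Put $s=\sin\Theta$. Place $x,y$ at $\pm\cos\Theta$ with $\cQ=1$, and $u_0,u_1$ at $\pm is$ with $\cQ=0$. Comparison with these four points gives $|\re z|\le\cQ\le((\re z)^2+s^2)^{1/2}$. Thus $a_\pm=\cQ\pm\re z$ satisfy $0\le a_\pm\le2$ and $a_+a_-\le s^2$. The surface is covered by $C\log(2/s)$ of the sets $\{a_+\le2^{j+1}s,\ a_-\le2^{-j}s\}$. After the boost $a_\pm\mapsto2^{\mp j}a_\pm$, each piece is a graph over a subset of a square of side $2s$. The total area is therefore at most $Cs^2\log(2/s)$, which is \eqref{areaineq}.
\end{proof}

\section{Crossing estimates}\label{s:rsw}

Everything in Sections~\ref{s:rsw} and~\ref{s:irr} also holds for the dual model. Fix a small absolute constant $\eps_0$ and put
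\[
L(\beta)=\min\{n:\ \min(\bar\pi(n,3n),\bar\pi^*(n,3n))<\eps_0\}.
\]
The averaged probability that $k$ disjoint annuli are all crossed is at most $(2\bar\pi)^k$. By a Peierls argument, primal or dual connections therefore decay exponentially beyond the scale $L(\beta)$. The first alternative gives $M=0$, the second gives $M>0$, and both are open conditions on $\beta$. Hence $L(\beta_c)=\infty$. We work at scales $n\le\kappa L(\beta)$.

An estimate holds \emph{with high probability} if, for each $\eta>0$, it holds outside an event of probability $\eta$, with constants and a minimal scale that depend on $\eta$.

\subsection{Concentration}

\begin{lem}\label{conc}
Let the terminals of a planar graph lie on a common face. Suppose that some edges carry our i.i.d.\ couplings and the others have fixed weights. Then:
\begin{enumerate}
\item[(i)] $\sum_e\E w(e)^2\le C$, where the sum is over the random edges;
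\item[(ii)] if $\bar c\le\delta$, then $\E c^2\le C\delta/\log(1/\delta)$;
\item[(iii)] if the graph is a lattice rectangle with two opposite sides wired and $\bar c\ge\kappa$, then $c\ge\kappa'$ with high probability.
\end{enumerate}
\end{lem}

\begin{proof}
Since $w(e)$ does not depend on $\theta_e$, \eqref{areaineq} gives $\sum\E w(e)^2\le C\,\E[c^2\log(2/c)]\le C\bar c$. This proves (i). Every probability measure satisfies $\Ent(g^2)\le2(\osc g)^2$, so by tensorization
\begin{equation}\label{ls}
\textstyle\Ent(g^2)\le2\sum_e\E(\osc_eg)^2 .
\end{equation}
With $g=c$ we get $\E c^2\log(1/\E c^2)\le C\bar c$, which proves (ii).

For (iii), put $\Lambda=\log(3/c)$ and $f=\min(\log\Lambda,T)$. By Chebyshev's inequality it suffices to show $\Var f\le CT$ for large rectangles. Changing a weight within a range bounded away from $0$ changes $c$ by a bounded factor. By \eqref{areaineq} and the Efron--Stein inequality, such changes contribute $O(1)$ to the variance. This settles the dual model. For the primal one, it remains to treat the variables $1_{J_e>0}$.

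For these we use Talagrand's inequality \cite{T}: $\Var f\le C\sum\|\nabla_ef\|_\varphi^2$, where the Orlicz norm satisfies $\|g\|^2_\varphi\le C\|g\|_2^2/\log(e/\P[g\ne0])$. Let $s_e$ be the decrease of $\log c$ when $e$ is deleted.

If $e$ lies on a cycle of $k$ present edges, then $s_e\le Ck$. If $e$ is a bridge that does not separate the terminals, then $s_e=0$. The volumes of the dual clusters of absent edges have exponential tails. Hence $\P[s_e>s]\le Ce^{-\kappa s}$ for $s\le4^T$ in large rectangles.

By \eqref{areaineq}, $\sum\min(s_e,1)^2\le C\Lambda$, summing over present edges. Split $\nabla_ef$ into $2T+2$ parts according to the size of $s_e$:
\begin{itemize}
\item the part $s_e\le1$ contributes $O(1)$;
\item the part $2^{j-1}<s_e\le2^j$, for $j\le2T$, contributes $C\,\E\psi(2^j/\Lambda)$, where $\psi(x)=x^{-1}\log^2(1+x)$;
\item the part $s_e>4^T$ contributes $Ce^TT^24^{-T}$.
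\end{itemize}
Since $\sum_j\psi(2^j/\Lambda)\le C$, the triangle and Cauchy--Schwarz inequalities give $\Var f\le CT$.
\end{proof}

\subsection{Gluing boundary arcs}
Let $A,A_1,A_2,E$ be boundary arcs of a lattice rectangle, with $A_2$ possibly empty. Join each vertex of $E$ to a ghost vertex $g$ by an edge of weight $h$. Put $m_A=c_h(A,g)$, and similarly for $A_i$. Let $\phi_h$ be the measure in which $A,A_1,A_2$ are wired separately.

\begin{lem}\label{unwire}
Assume that $\bar c(A,E)\ge\kappa$, and that for all $h$
\[
\bar\phi_h(A\leftrightarrow A_1\cup A_2)\ge\kappa\,\bar m,\qquad m:=m_A+m_{A_1}+m_{A_2}.
\]
Then $\bar c(A,A_1)+\bar c(A,A_2)\ge\kappa'$.
\end{lem}

\begin{proof}
Choose $h$ so that $\bar m=\delta$. By \eqref{sub}, each of the three wired arcs has magnetization at most $m$. At $h=0$, the correlation of $A$ with $A_i$ is at most $c(A,A_1)+c(A,A_2)$. So \eqref{ghs} and Lemma~\ref{conc}(ii) give
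$\kappa\delta\le2\bar c(A,A_1)+2\bar c(A,A_2)+C\delta/\log(1/\delta)$. Take $\delta$ small.
\end{proof}

The hypothesis is checked as follows. Let $\Gamma$ be the leftmost open lattice path from one wired arc to $g$, possibly among paths that stay to the right of a given line. Let $A'$ be another wired arc, lying on its right. The probability $\phi_h(\Gamma=\gamma)$ equals $\phi_h(\gamma\text{ is open})$ times a factor that depends only on the couplings to the left of $\gamma$. It is thus increasing in the couplings to the right. By the Harris inequality,
\begin{equation}\label{attach}
\bar\phi_h(\Gamma=\gamma,\ \gamma\leftrightarrow A')\ge\bar\phi_h(\Gamma=\gamma)\,\bar c(\gamma,A').
\end{equation}
The same holds with left and right exchanged. If $\gamma$ separates $A'$ from an arc $D$, then $\bar c(\gamma,A')\ge\bar c(D,A')$.

\begin{lem}\label{glue}
Let $A,A_1,E_0,D$ be boundary arcs in cyclic order. If $\bar c(A,E_0)\ge\kappa$ and $\bar c(A_1,D)\ge\kappa$, then $\bar c(A,A_1)\ge\kappa'$.
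\end{lem}

\begin{proof}
By \eqref{sub}, we can split $E_0$ into arcs $D',E$ sharing one vertex, with $D'$ closer to $A_1$ and $\bar c(A,D'),\bar c(A,E)\ge\kappa/2$. Paths from $A$ to $E$ separate $A_1$ from $D$. Paths from $A_1$ to $E$ separate $A$ from $D'$. By \eqref{attach}, Lemma~\ref{unwire} applies.
\end{proof}

\subsection{Long rectangles}
The reflection used in the next proof follows the idea of symmetric domains from \cite{BDC,DST}.

\begin{prop}\label{rsw}
Let $T$ be a $\rho n\times n$ rectangle with $\rho$ fixed, and let $T'$ be $T$ with a square added at each end. With high probability, $\phi^0_{T'}(T\text{ is crossed lengthwise})\ge\kappa$. At a wired end, the added square is not needed.
\end{prop}

\begin{proof}
Put $k=n/100$, $d=10k$ and $A=[-k,k]\times\{0\}$. Since $\bar\pi(n,3n)\ge\eps_0$, \eqref{sub} provides an arc of $\partial B_{3n}$ of length $2k$ whose averaged correlation with $B_n$ is at least $\kappa$. Hence, in the upper half-plane,
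\begin{equation}\label{arm}
\bar c(A,P)\ge\kappa\quad\text{for every cross-cut }P\subset B_{2n}\text{ surrounding }A.
\end{equation}
Apply this to three sides of the square $[-\frac n2,\frac n2]\times[0,n]$. By \eqref{sub} and symmetry, $\bar c(A,\cdot)\ge\kappa$ for the right side or for the top. In the second case, the square is also crossed horizontally with averaged probability at least $\kappa$, and Lemma~\ref{glue} gives the bound for the right side again.

Enlarge the square to $[-2n,\frac n2]\times[0,n]$. Split its right side into three consecutive arcs, each with $\bar c(A,\cdot)\ge\kappa$, and let $E$ be the middle one. Put $A_1=A+d$ and $A_2=A-d$. A path from $A_i$ to $E$ separates $A$ from one of the two outer arcs. So \eqref{attach} gives $\bar\phi_h(A\leftrightarrow A_i)\ge\kappa\bar m_{A_i}$.

Now suppose that there is an open path from $A$ to $g$. If one exists in $\{x>-d\}$, take the leftmost such path. It meets the line $x=d$. Otherwise the rightmost path meets the line $x=-d$. Stop the chosen path when it first hits this line, and reflect it across the line. The two pieces form a symmetric cross-cut of our domain surrounding $A_1$, respectively $A_2$. By \eqref{arm}, \eqref{sub} and symmetry, $\bar c(\gamma,A_i)\ge\kappa$. So \eqref{attach} gives $\bar\phi_h(A\leftrightarrow A_1\cup A_2)\ge\kappa\bar m_A$.

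Lemma~\ref{unwire} now yields $\bar c(A,A+d)\ge\kappa$ in a long strip of height $n$. Apply Lemma~\ref{glue} to the interlaced pairs $(A,A+s)$ and $(A+s-3k,A+s+7k)$. This increases the distance from $s$ to $s+7k$. After boundedly many steps we get $\bar c(T')\ge\kappa$ with the ends wired.

Under this wiring, and given a crossing of $T$, each added square $S_i$ has a transversal dual crossing with probability at least $\frac12(1-c(S_i))$. Between two such crossings, the measure is dominated by $\phi^0_{T'}$. So the probability in question is at least $\frac14c(T')(1-c(S_1))(1-c(S_2))$. Apply Lemma~\ref{conc}(iii) to the model and to its dual.
\end{proof}

Proposition~\ref{rsw} provides primal and dual paths in corridors of any fixed shape, whatever the configuration outside them. We record three standard consequences (cf.\ \cite{DST,DM}), all valid with high probability.
\begin{enumerate}
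\item[(R1)] Conditioning on one side of an annulus of fixed shape changes probabilities on the other side by a factor at most $C$. The number of clusters crossing the annulus has an exponential tail.
\item[(R2)] Fix $a,\eta>0$ and let $K$ be large. All annuli of radii $r$ and $K^ar$ centered in $B_{Kr}$ have $\pi,\pi^*\le\eta$.
\item[(R3)] Let $s$ be small. The probability that a rectangle of size $r$ is crossed, but is no longer crossed when lengthened by $sr$, is at most $\eta$.
\end{enumerate}
For (R2), note that disjoint dyadic annuli are independent, and each has circuit probabilities at least $\kappa$ except with arbitrarily small probability. A union bound then applies. For (R3), condition on the lowest crossing and use circuits around its endpoints and around the corners.

\section{Irrelevance of the disorder}\label{s:irr}

\subsection{Transmission of influence}
We need a version, in random environment, of the quasi-multiplicativity of the mixing rate due to Duminil-Copin and Manolescu \cite{DM}. Put $R=1000r$. The \emph{streets} are the complement of the boxes $B_r(z)$, $z\in10r\Z^2$. Couplings in the streets have our law. Inside these boxes they may have any law, provided that different boxes are independent of each other and of the streets.

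Consider a graph with terminals $x,y$ that contains $B_R$, and put $F=1_{x\leftrightarrow y}$. Let $g\in[0,1]$ be an increasing function of the boundary condition induced on $B_r$. It may depend on the couplings in $B_r$. Put $\delta(\rho)=\phi^1_{B_\rho}(g)-\phi^0_{B_\rho}(g)$.

\begin{prop}\label{trans}
For every $\eta>0$ and large $r$, there is an event of probability at least $1-\eta$, determined by the streets in $B_R$, on which
\[
\delta(4r)\ge\eta\,\delta(r),\quad w(B_{R/4})\ge\eta\,w(B_R)\quad\Longrightarrow\quad\Cov_\phi(F,g)\ge\kappa\,\delta(r)\,w(B_R).
\]
\end{prop}

\begin{proof}
The event requires the estimates of Section~\ref{s:rsw} for finitely many rectangles in the streets. They are chosen in the order in which they appear below.

\emph{Step 1: a sensitive rectangle.} Let $O$ be an intersection of four crossing events that produces an open circuit in $B_{4r}\setminus B_{2r}$, and let $O^*$ be its dual analogue. Conditioning on the outermost circuit gives $\phi(g|O)-\phi(g|O^*)\ge\delta(4r)$. By \eqref{cover}, one of these rectangles $T$ has an open crossing event $\mathcal C$ with $\Cov(g,\mathcal C)\ge\kappa\delta(r)$.

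\emph{Step 2: four arms.} Put $g_T=\phi(g|\omega_T)$ and $\phi'=(1+\frac{g_T-\phi(g)}{2\delta(r)})\phi$. The density is increasing and lies in $[\frac12,\frac32]$. Sample $\omega\le\omega'$ with laws $\phi,\phi'$, first in $T$, and then edge by edge from the conditional FK laws with common uniform variables. With probability at least $\kappa_1$, $\omega'$ has an open crossing of $T$ and $\omega$ has a transversal dual one. Fix four disjoint corridors from the sides of $T$ to the boundary of $B=B_{6r}$.

By (R3), we can choose $s$ so that, outside an event of probability $\kappa_1/2$, the rectangle lengthened by $sr$ is crossed in $\omega'$ with conditional probability at least $\frac12$. Sample the two added strips and the two corridors adjacent to them. Require in addition that $\omega$ has open paths along these corridors, attached to transversal crossings of the strips. All these events increase in the uniform variables, so they hold together with probability at least $\kappa_2$.

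Next choose $s'\ll s$ so that, outside an event of probability $\kappa_2/2$, the dual crossing of $\omega$ extends by $s'r$ with conditional probability at least $\frac12$. Treat the other two corridors in the same way. With probability at least $\kappa_3$, the configuration $\omega$ then has two open arms to $\partial B$ that are separated by a dual crossing of $B$ and are joined in $\omega'$.

Let $\mathcal E$ be the event that these two arms are connected outside $B$. Joining them inside $B$ multiplies the conditional measure by $1+1_{\mathcal E}$. Hence
\[
\frac{\Cov(F,g)}{2\delta(r)}\ \ge\ \phi'(F)-\phi(F)\ \ge\ \tfrac12\,\mathrm E\big[\Cov(F,\mathcal E\,|\,\omega_B)\,;\ \text{four arms as above}\big].
\]

\emph{Step 3: repetition outside $B$.} Given $\omega_B$, the function $\phi(F|\omega_{B_R})$ is increasing and has oscillation at most $w(B_R)$. Its means given an open and given a dual circuit around $B_{R/4}$ differ by at least $w(B_{R/4})$. Step~1 therefore gives a sensitive rectangle in $B_{R/2}\setminus B_{R/4}$.

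Repeat Step~2, with corridors leading from this rectangle to the four arms. The arms are extended across $\partial B$ in the same way as the crossings of $T$: the open ones first, then the dual ones by a much smaller length. By (R3), this excludes a set of $\omega_B$ of probability at most $\kappa_3/2$. With probability at least $\kappa$, the event $\mathcal E$ then holds in the upper configuration, while a dual circuit prevents it in the lower one. Thus $\Cov(F,\mathcal E|\omega_B)\ge\kappa\,w(B_R)$.
\end{proof}

Write $W_z(\rho)=\E w(B_\rho(z))$.

\begin{lem}\label{doubling}
We have $W_z(R)\le C\sum_{z'}W_{z'}(R/4)$, where $z'$ runs over the grid points in $B_{2R}(z)$.
\end{lem}

\begin{proof}
Build a circuit around $B_R(z)$ from crossings $\mathcal C_i$ in the streets, each lying well inside a box $b_i=B_{R/4}(z_i)$. Put $f_i=\phi^0_{b_i}(\mathcal C_i)$ and $f=\prod f_i$. Let $c^+$ be the value of $c$ with $B_R(z)$ wired. By \eqref{cover},
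$f\,(c^+-c)\le\Cov_\phi(F,\cap\mathcal C_i)\le\sum w(b_i)$.
Now take expectations. We have $\E[fc^+]\ge\E f\,\E c^+$. Applying \eqref{cover} to the couplings gives $\E[fc]\le\E f\,\E c+\sum\E w(b_i)$. Since $\E f\ge\kappa$, this bounds $\E[c^+-c]$. The effect of deleting the box is bounded by duality.
\end{proof}

\begin{cor}\label{summed}
Let $V$ be a set of grid points and let $V'$ be the set of grid points within distance $d$ of $V$. Suppose that the graph contains $B_{3R}(z)$ for all $z\in V'$, and that functions $g_z$ as above satisfy $\E\delta_z(4r)\ge\lambda\,\E\delta_z(r)\ge\lambda\delta_0$. Then, with $\kappa=\kappa(\lambda)$,
\[
\textstyle\sum_{z\in V'}\E\Cov(F,g_z)\ \ge\ \kappa\,\delta_0\big(\sum_{z\in V}W_z(R)-C|V'|2^{-d/R}\big).
\]
\end{cor}

\begin{proof}
The two hypotheses of Proposition~\ref{trans} depend on disjoint sets of couplings. Its exceptional event is independent of $\delta(r)$ and $w(B_R)$. For small $\eta$, this gives
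\[
\E\Cov(F,g_z)\ge\kappa_\eta\,\delta_0\big(\tfrac\lambda2W_z(R/4)-2\eta W_z(R)\big).
\]
Sum over $z$ with the weights $2^{-\dist(z,V)/R}$, apply Lemma~\ref{doubling}, and take $\eta$ small.
\end{proof}

\begin{lem}\label{many}
Let $c=\pi(n,3n)$, in an environment dominated by the i.i.d.\ one, and suppose that $\bar c\ge\eta$. Partition the edges into blocks of diameter at most $20r$. Then the sum of $\E w(b)$ over the blocks at distance at least $n/5$ from the boundary tends to infinity as $n/r\to\infty$, uniformly in $r\ge1$.
\end{lem}

\begin{proof}
By FKG, $\phi[w(b\,|\,\omega_S)]\le w(b)$ for every set $S$ disjoint from $b$. Hence the OSSS inequality of \cite{DRT} holds for algorithms that query whole blocks:
\[
\textstyle\Var_\phi F\le\sum_b\phi(b\text{ is queried})\,w(b).
\]
Indeed, in its proof, two consecutive hybrid configurations lie between those obtained by wiring and by deleting the current block.

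Choose at random a union of blocks approximating an annulus, with inner radius in $[1.2n,1.4n]$ and outer radius in $[2.6n,2.8n]$. Condition on the configuration outside it. Because of dual circuits, the conditional probability of $F$ is at most $1-\kappa$, with high probability. The mean conditional variance is then at least $\kappa c$.

Now explore the open clusters of the boundary of the chosen annulus. By (R2), with high probability, every block at distance $\sqrt{nr}$ or more from this boundary is queried with probability $o(1)$. A given block is closer than that with probability $o(1)$. Thus $\kappa\le o(1)\sum_b\E w(b)$.
\end{proof}

\subsection{The mixing rate}
Delete an edge $e$, and let $g$ be the conditional probability, given the boundary condition on $B_r(e)$, that its endpoints are connected. Write $\Delta_e(\rho)$ for the corresponding $\delta(\rho)$, and put $D(\rho)=\E\Delta_e(\rho)$ and $U(\rho)=\rho^2D(\rho)$. Wiring two vertices together multiplies $Z$ by one plus their correlation. Therefore $w(e)\ge\frac12\Cov(F,g)$, and $w(e)\le2\Delta_e(\rho)$ whenever the graph contains $B_\rho(e)$.

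Suppose that $D(4r)\ge\lambda D(r)$. Let $V$ be a set of diameter at most $Cn$ whose $2n$-neighborhood lies in the graph. Summing Corollary~\ref{summed} over the translates of the grid gives
\begin{equation}\label{growth}
\textstyle C\,U(n)\ \ge\ \sum_{\dist(e,V)\le n}\E w(e)\ \ge\ \kappa\,U(r)\big(\sum_b\E w(b)-o(1)\big).
\end{equation}
Here $b$ runs over the squares of side $10r$ of a tiling that meet $V$, and $o(1)\to0$ as $n/r\to\infty$.

\begin{prop}\label{rate}
For $r_0\le r\le n\le\kappa L(\beta)$, with some $a>0$,
\[
\E\Delta_e(r)^2\le Cr^{-2},\qquad D(4r)\ge\kappa D(r),\qquad U(n)\ge\kappa(n/r)^aU(r).
\]
Moreover, $U(r)\le C\sum_e\E w(e)$ for the crossing of a square of side $10R$.
\end{prop}

\begin{proof}
By Lemma~\ref{many} with single edges as blocks, $U(n)\ge\kappa$. So a point $s$ maximizing $s^3D(s)$ on $[1,n]$ is large when $n$ is large. Since $D(s)\ge D(s/4)/64$, we may use \eqref{growth} with $r=s/4$. Together with Lemma~\ref{many}, it gives $U(n)>U(s)$ if $n/s$ is large. This contradicts maximality, so $s\ge\kappa n$. Choosing $n$ so that $4r\le s\le Cr$, we get $D(4r)\ge D(s)\ge(r/s)^3D(r)$. Now \eqref{growth} applies to all large $r$. It gives $U(Kr)\ge2U(r)$ for a fixed $K$, hence the third bound.

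In a square of side $10R$, let $e\in B_R$. Four corridors show that $w(B_{R/4}(e))\ge\kappa$ with high probability. By Proposition~\ref{trans},
\[
\Delta_e(4r)\le(\eta+1_{\rm bad})\Delta_e(r)+C_\eta w(e),
\]
where the bad event has probability at most $\eta$ and is independent of $\Delta_e(r)$. Taking expectations gives the last claim. Taking $L^2$ norms and using Lemma~\ref{conc}(i) gives $4r\|\Delta_e(4r)\|_2\le\frac12r\|\Delta_e(r)\|_2+C$, which proves the first.
\end{proof}

\begin{theo}\label{irr}
If the couplings are not deterministic and $\beta=\beta_c$, then $rD(r)\to0$ as $r\to\infty$.
\end{theo}

\begin{proof}
Suppose that $rD(r)\ge\lambda$ for arbitrarily large $r$. Fix such an $r$ and consider the crossing of a square of side $n\to\infty$. Tile it by squares $b$ of side $10r$. By Lemma~\ref{conc}(i), $\sum_e\|w(e)\|_2\le Cn$, and the edges within distance $\sqrt n$ of the boundary contribute $o(n)$. Discard the tiles in this layer. For the remaining ones, Corollary~\ref{summed} gives
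\[
\textstyle\sum_b\E w(b)\le Cn/U(r)\le Cn/(\lambda r).
\]

As in \cite{CCFS}, we tilt the law of the couplings. Let $\E_s$ be the expectation with density proportional to $\exp(\frac sr\sum_{e\in b}t_e)$. For $0\le s\le K\le r$, we have $\frac d{ds}\E_sc\ge\frac\kappa r\sum_{e\in b}\E_sw(e)$. The total change of $\E_sc$ is at most $\E w(b)$. For $e\in b$, let $\varrho^r_e$ be the average of these densities over $s\in[0,K]$. Then
\[
\textstyle\sum_e\E[\varrho^r_e\,w(e)]\le\frac{Cr}K\sum_b\E w(b)\le\frac{Cn}{\lambda K}.
\]

We have $\E\varrho_e^r=1$, and $\E[\varrho^r_e\varrho^{r'}_e]\le\exp(CK^2r/r')$ for $r\le r'$. So the average $\varrho_e$ over many widely separated such scales $r$ satisfies $\|\varrho_e-1\|_2\le1/K$. Consequently,
\[
\textstyle\sum_e\E w(e)\le\frac{Cn}{\lambda K}+\frac1K\sum_e\|w(e)\|_2+o(n).
\]
Since $K$ is arbitrary, the left side is $o(n)$. By Proposition~\ref{rate}, $U(r)=o(r)$, a contradiction.
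\end{proof}

\subsection{Resampling a box}

\begin{lem}\label{resample}
Let $\beta=\beta_c$, let $\theta$ be i.i.d.\ in $B_{4r}$, and obtain $\theta'$ by resampling it in $B_r$. Then $\sup|c(\theta)-c(\theta')|\to0$ in probability as $r\to\infty$. The supremum is over all graphs containing $B_{4r}$, with arbitrary weights and terminals outside it.
\end{lem}

\begin{proof}
We may assume that the couplings are random. For a boundary condition $\zeta$ on $B_{2r}$, put $\Psi_\zeta=\log(Z^\zeta/Z^0)$. For $e\in B_r$, we have $0\le\partial\Psi_\zeta/\partial t_e\le\Delta_e(r)$.

Condition on the couplings outside $B_r$, and write $\E'$ for this expectation. Let $\Psi_\zeta$ have variance $v$ and martingale differences $V_k$. The inequality of Falik and Samorodnitsky \cite{FS} states that $v\log(v/\sum(\E'|V_k|)^2)\le\sum\Ent(V_k^2)$. Apply \eqref{ls}, bound $\osc_eV_k$ by $\int|\partial_eV_k|\,dt_e$, and use orthogonality in $k$. This gives
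\[
\textstyle v\log(v/S_1)\le CS_2,\qquad S_1=\sum_e(\E'\Delta_e(r))^2,\quad S_2=\sum_e\E'\Delta_e(r)^2.
\]
Here $\E S_2\le C$. Treating separately the edges within $\eps r$ of $\partial B_r$, we get $\E S_1\le Cr^2D(\eps r)^2+C\eps$. By Theorem~\ref{irr}, the quantity $\ell(\zeta)=\Psi_\zeta(\theta')-\Psi_\zeta(\theta)$ tends to $0$ in conditional probability, uniformly in $\zeta$.

By (R1), three facts hold with high probability. First, $|\ell|\le C$. Second, in any ambient graph, the law of $\omega$ on $B_{3r}\setminus B_{2r}$ is at most $C$ times its law under $\phi^0_{B_{4r}\setminus B_r}$. Third, the number of clusters crossing this annulus is tight. Given the configuration on the annulus, $\zeta$ is determined by a partition of these clusters. Fubini's theorem then gives $\sup\phi(|\ell(\zeta)|)\to0$ in probability.

Finally, $Z(\theta')/Z(\theta)=\phi(e^{\ell(\zeta)})\,Z^0(\theta')/Z^0(\theta)$. Apply this both with and without wiring the terminals together, which changes $Z$ by the factor $1+c$.
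\end{proof}

\section{Periodic environments and conformal invariance}\label{s:per}

\subsection{A critical periodic environment}
Let $\beta=\beta_c$ and $N=10r$. Let $\theta^{\rm per}$ be invariant under $z\mapsto iz$ and $z\mapsto z+2N$, with i.i.d.\ values on the orbits, independent of $\theta$. The centers of the rotations form the grid $N\Z^2$. Away from this grid, $\theta^{\rm per}$ is locally i.i.d.

\begin{lem}\label{tune}
There are $\eps_N\to0$ and weights $\theta^*\in(0,\frac\pi2)$, determined by $\theta^{\rm per}$ and having the same symmetries, with the following properties. Outside the boxes $B_{\eps_NN}(z)$, $z\in N\Z^2$, we have $|\theta^*-\theta^{\rm per}|\le e^{-N}$. With probability tending to one, $\theta^*$ is critical.
\end{lem}

\begin{proof}
Fix small $\eps,\eta>0$. In $\theta$, delete each box $b_z=B_{\eps N}(z)$ independently with probability $s$, and let $c=\pi(KN,3KN)$. Let $g_z(\zeta)$ be the ratio of the partition functions of $B_r(z)$ with and without $b_z$, divided by its maximum over $\zeta$. Restoring $b_z$ increases $c$ by at least $\Cov(F,g_z)$.

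With high probability, $g_z\ge\kappa$ by (R1), and deleting $b_z$ lowers the crossing probability of $B_{4r}(z)$ by at least $\kappa(\eps)$. Hence $\E\delta_z(4r)\ge\kappa(\eps)$. By Corollary~\ref{summed} and Lemma~\ref{many}, if $K$ is large then $d\bar c/ds\le-1$ as long as $\bar c\ge\eta$. So $\bar c\le\eta$ at $s=1$, for all large $N$.

Apply Lemma~\ref{resample} square by square outside the boxes $B_{2\eps N}(z)$. It shows that $\theta^{\rm per}$, with these boxes deleted, has $\bar\pi(KN/2,4KN)\le\eta+o(1)$. By periodicity and a Peierls argument, this model is disordered, except with probability $C\eta+o(1)$. Dually, it is ordered when the boxes are wired. Both criteria are stable under changes of the weights by $e^{-N}$. The critical temperature of a periodic model is continuous in its couplings \cite{CDC}. So some interpolation between the two environments is critical. Let $\eps,\eta\to0$ slowly.
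\end{proof}

A \emph{mixture} is an environment equal to $\theta^*$ on a finite union of squares, fixed in units of $N$, and equal to $\theta$ elsewhere.

\begin{lem}\label{mix}
The values of $c$ in two mixtures differ by $o(1)$ in probability. This is uniform over graphs that contain a fixed neighborhood of the set where the mixtures differ.
\end{lem}

\begin{proof}
A box $B_{\eta N}(z)$ with $z\in N\Z^2$ has small influence when $\eta$ is small, with high probability. Indeed, the dyadic annuli around $z$ are independent, and circuits in them can be built from rectangles on which the couplings are i.i.d. Outside these boxes, apply Lemma~\ref{resample} finitely many times.
\end{proof}

Let $A'\Subset A$ be concentric annuli, fixed in units of $N$. Since $\theta$ and $\theta^*$ are independent, two applications of Lemma~\ref{mix} and monotonicity give, in every mixture,
\begin{equation}\label{median}
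\pi(A)\le\operatorname{median}\pi(A';\theta)+o(1)\quad\text{in probability}.
\end{equation}
In particular, there is a constant $C_0$ such that $\pi(2N,C_0N;\theta^*)\le\frac12$ with probability tending to one.

\subsection{Test spinors}
We use two results on s-embeddings. A complex spinor $\cX$ defines $\cS$ and $\cQ$ through the increments $\cX^2$ and $|\cX|^2$. If $\cS$ is a proper embedding, real spinors correspond to \emph{s-holomorphic} functions $f$ on quads via $Y(c)=\re(f\cX(c))$.
\begin{enumerate}
\item[(S1)] A critical doubly periodic model has a proper doubly periodic s-embedding with periodic $\cQ$, unique up to similarity \cite[Lemma~2.3]{Ch}, \cite{KLRR}.
\item[(S2)] Suppose that $|\cQ(p)-\cQ(p')|\le\frac12|\cS(p)-\cS(p')|$ whenever $|\cS(p)-\cS(p')|\ge\delta$. Then, on concentric discs of radii $\rho'>\rho\ge C\delta$, s-holomorphic functions satisfy $\osc_\rho f\le C(\rho/\rho')^{\kappa}\osc_{\rho'}f$, with absolute constants \cite[Theorem~2.18]{Ch}, \cite[Proposition~6.13]{CLR}.
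\end{enumerate}

\begin{prop}\label{test}
Suppose that $\theta^*$ is critical and $\pi(2N,C_0N)\le\frac12$. For fixed $a,b\in\mathbb C$ and all $n\ge N$, there is a real spinor $Y$ such that
\[
\textstyle H_Y(nz)=\re\int(a+bz)^2dz+O(N/n)
\]
on bounded sets of $z$. The error is uniform in $N$ and in the weights.
\end{prop}

\begin{proof}
By (S1) and the rotational symmetry, we can normalize so that $\cS(z)-z$ is periodic. For generic $\alpha$ with $|\alpha|=1$, the spinor $\re(\alpha\cX)$ has no zeros. Its primitive is $H=\frac12(\re\alpha^2\cS+\cQ)$. Apply Lemma~\ref{barrier} to a descending path from the minimum of $H$ in $B_{2N}$. It gives
\[
\osc_{B_{2N}}H\le\tfrac14\osc_{B_{2C_0N}}H\le\tfrac14(\osc_{B_{2N}}H+CN).
\]
Thus $\cS(z)=z+O(N)$ and $\cQ=O(N)$, and (S2) applies with $\delta=CN$.

Consider s-holomorphic functions with $f(z+p)=f(z)+\ell(p)$ for all periods $p$, where $\ell$ is real-linear. On the torus, there are two real unknowns and two real equations per quad, and $\ell$ has four more parameters. So these functions form a space of dimension at least four. By (S2), $f=\mathrm{const}+\ell(z)+O(N\|\ell\|)$. In particular, $\ell=0$ only for constants, so the admissible $\ell$ form a space of dimension at least two.

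Extend $\cQ$ to the quads as in Proposition~\ref{area}. The forms $f\,dz+\bar f\,d\cQ$ and $\re(f^2dz)+|f|^2d\cQ$ are closed, because along the edges their increments are $2Y\cX$ and $2Y^2$. Integrating the first over large circles shows that $\ell$ is complex-linear. Hence every complex-linear $\ell$ occurs. Take $f=\sqrt{2/n}\,(a+bz/n+O(N/n))$ and integrate the second form along segments. Since $|d\cQ|\le|dz|$ and $\cQ=O(N)$, an integration by parts gives the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{conf}}
It is enough to prove almost sure convergence along a subsequence of any given sequence $n\to\infty$. For $K\in\mathbb N$, take $N\approx n/K$. Choose the subsequence so that Lemmas~\ref{tune} and~\ref{mix} and the bound \eqref{median} hold almost surely, for all $K$ and all rational squares and annuli.

Take any marked domains $\Omega_n$ as in the theorem. We may assume that $n^{-1}\Omega_n\to\Omega$ in the Carath\'eodory sense and that $\Theta(\Omega_n)\to\Theta$. We must show that $\sin^2\Theta=u(\Omega)$. Replace $\theta$ by $\theta^*$ on compact sets exhausting $\Omega$, with $K\to\infty$. If both limits are taken slowly enough, $\Theta$ is unchanged and \eqref{median} still holds. Let $\sH_n$ be given by Proposition~\ref{area}. Let $\sh_\Theta$ be the bounded harmonic function in $\Omega$ with the limiting boundary values. We claim that $\sH_n\to\sh_\Theta$.

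\emph{Boundary values.} Take a point of a free arc $u_q$ in the uniformizing disc. By Wolff's lemma, a small neighborhood of it is cut off in $n^{-1}\Omega_n$ by a cross-cut $P'$ of small diameter. By Beurling's estimate, every path from $P'$ to the other arcs has diameter at least $\kappa$. Lemma~\ref{barrier}, \eqref{median} and the maximum principle therefore give $\sH_n-\sH_n(u_q)\le\eta I$ in this neighborhood, with $\eta$ small. The trace of this matrix is nonnegative, so its norm is at most $\eta$. Wired arcs are treated by duality.

\emph{Harmonicity.} We argue as for monotone schemes \cite{BS}. Fix a unit vector $\mathbf v$, and let $h^+$ be the upper semicontinuous upper limit of $\mathbf v^\top\sH_n\mathbf v$. Suppose that $h^+-\psi$ has a local maximum at a point where $\Delta\psi<0$ and $\nabla\psi\ne0$. Match the gradient and the traceless Hessian of $\psi$ by a polynomial from Proposition~\ref{test}. Then $h^+$ minus this polynomial has a strict local maximum, which contradicts Lemma~\ref{comp}.

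Suppose now that $h^+>\mathbf v^\top\sh_\Theta\mathbf v$ somewhere. Let $\psi$ be $\mathbf v^\top\sh_\Theta\mathbf v$ plus a small strictly superharmonic function that tends to $+\infty$ at the marked points. Then $h^+-\psi$ attains its maximum in a compact set, at a point $z_0$ say. As in \cite{JLM}, consider $\mu(y)=\max_z(h^+(z)-\psi(z+y))$ for small $y$, with $z$ near this compact set. We have just seen that $\nabla\psi=0$ at all maximizers. So $\mu(y')\ge\mu(y)-C|y-y'|^2$, and $\mu$ is constant. Then $\psi$ has a local minimum at $z_0$, which is impossible. The lower limit is treated in the same way, and the claim follows.

\emph{Identification of $\Theta$.} In the half-plane, the normal derivative of $\sh_\Theta$ at $x\in\mathbb R$ is proportional to $\sum_j(-1)^j\mathbf e_j\mathbf e_j^\top/(x-x_j)$. The unit vectors $\mathbf e_j$ make the angles $0,\Theta,\frac\pi2,\frac\pi2+\Theta$ with $\mathbf e_1$. The determinant of this sum has simple poles and is $O(x^{-4})$, so it equals $A/\prod_j(x-x_j)$. By \eqref{achr}, it is nonpositive on all four arcs. Hence $A=0$. The vanishing of the residue at $x_1$ reads
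\[
\frac{\sin^2\Theta}{x_1-x_2}-\frac1{x_1-x_3}+\frac{\cos^2\Theta}{x_1-x_4}=0,
\]
that is, $\sin^2\Theta=u(\Omega)$.\qed

\begin{cor}\label{hole}
For the crossing of the square $B_{5n}$ at $\beta_c$, every box $b\subset B_{2n}$ of side $\eps n$ satisfies $\liminf_n\E w(b)\ge\kappa\eps/\log(1/\eps)$.
\end{cor}

\begin{proof}
Wire a disc $S$ of radius $\eps n/4$ at the center of $b$, and use the weights $\theta^*$ in the rest of $b$. This gives a lower bound for $c$ with $b$ wired. Repeat the preceding proof, and let $\Theta$ be the limiting angle. Without the disc, the limit is $\frac\pi4$, and we may assume that $\Theta$ is close to it.

Lemma~\ref{comp} allows larger weights on one side. So the comparison of lower limits with harmonic functions remains valid across $S$, and $\sH_n\ge\sh_\Theta-o(1)$.

At $\Theta=\frac\pi4$, the sum in the last step is $\prod_j(x-x_j)^{-1}$ times a singular symmetric matrix of real quadratic polynomials. This matrix is $\pm\ell\ell^\top$, where $\ell$ is a real vector of independent linear polynomials. Hence no function $\mathbf v^\top\sh_\Theta\mathbf v$ has a critical point in $B_2$. Since $\sH_n$ is constant on $S$, the excess $\mathbf v^\top(\sH_n-\sh_\Theta)\mathbf v$ is at least $\kappa\eps-o(1)$ on a disc of radius $\kappa\eps$. By comparison with the Green function $G$,
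\[
\sH_n\ge\sh_\Theta+\kappa\eps\,(\log\tfrac1\eps)^{-1}G\cdot I-o(1).
\]
At the midpoint of a free arc, the inner normal derivative of $\sh_\Theta$ is at least $-C|\Theta-\frac\pi4|\,I$. By \eqref{achr}, $\sH_n-\sH_n(u_q)$ is nowhere positive definite. So $|\Theta-\frac\pi4|\ge\kappa\eps/\log\frac1\eps$, and $\Theta\ge\frac\pi4$ by monotonicity.
\end{proof}

\section{Critical exponents}\label{s:exp}

\subsection{Interfaces and the critical magnetization}\label{s:arm}
Let $\beta=\beta_c$. Consider the FK interface in a domain with one wired and one free arc. Let $g_t$ be its Loewner maps and $W_t$ its driving function, stopped when $t$ or $|W_t|$ reaches a fixed value.

Wire a short piece of the free arc near a distant point $y>0$. By (R2), this changes the law of the stopped interface arbitrarily little in total variation. The conditional probability that this piece is connected to the wired arc is a martingale. By Theorem~\ref{conf}, after normalization it is uniformly close to
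\[
\Big(\frac{y\,g_t'(y)}{g_t(y)-W_t}\Big)^{1/2}=1+\frac{W_t}{2y}+\frac{3W_t^2-16t}{8y^2}+O(y^{-3}).
\]
So $W_t$ and $W_t^2-\frac{16}3t$ are asymptotically martingales, and their jumps are small by Beurling's estimate. As in \cite{LSW,CDHKS}, $W$ converges in law to $\sqrt{16/3}$ times a Brownian motion. This holds in probability over the couplings, uniformly over domains as in Theorem~\ref{conf}.

Put $m(n)=\langle\sigma_0\rangle^+_{B_n}$. Using open circuits, we have
\begin{equation}\label{qm}
\kappa\,m(4r)\,\pi(r,n)\le m(n)\le m(r)\,\pi(r,n).
\end{equation}
This holds with high probability, and also when each factor is replaced by its average.

\begin{prop}\label{onearm}
For every $K$ and all large $r$, $\kappa K^{-1/8}\le\bar\pi(r,Kr)\le CK^{-1/8}$. Consequently, $\bar m(n)=n^{-1/8+o(1)}$.
\end{prop}

\begin{proof}
By \eqref{qm} and \eqref{median}, it suffices to show that $m(Kr)/m(r)$ is comparable to $K^{-1/8}$ with probability at least $\frac34$. We use the radial exploration of \cite{SSW}. Let $\alpha/2\pi$ be the harmonic measure of the free arc seen from $0$, and let $-t$ be the logarithm of the relative conformal radius. For $\mathrm{SLE}_{16/3}$,
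\[
d\alpha=\sqrt{16/3}\,dB+\tfrac23\cot(\alpha/2)\,dt,
\]
and $e^{t/8}\cos^{1/2}(\alpha/4)$ is a local martingale. Near $0$ and $2\pi$, the process $\alpha$ behaves like a Bessel process of dimension $\frac32$. Start it at $0$, reflect it there and kill it at $2\pi$. Its survival probability at time $T$ is then comparable to $e^{-T/8}$, also if we require $\alpha_T\le\pi$.

Start from the wired box $B_{Kr}$. Split its boundary into $1/\eps$ arcs of equal harmonic measure. By the submodularity in \eqref{sub}, we can make one of them free and lose at most a fraction $\eps$ of $\langle\sigma_0\rangle$. Explore the interface, along which $\langle\sigma_0\rangle$ is a martingale. Restart whenever the harmonic measure of the free arc drops to $\eps/2$:
\begin{itemize}
\item for the upper bound, wire the whole boundary and choose a new free arc as before;
\item for the lower bound, enlarge the free arc to measure $\eps$.
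\end{itemize}
Stop when the conformal radius is $16r$, or when the wired arc has measure $\eps$.

As $r\to\infty$ and then $\eps\to0$, both procedures converge to the reflected diffusion. The number of restarts is $O(\eps^{-1/2})$ in probability, so the total loss is negligible. Throughout, $\langle\sigma_0\rangle\le m(r)$. When the wired arc has measure $\eps$, $\langle\sigma_0\rangle=o(m(r))$ by (R2). At the final radius, on the event $\alpha\le\pi$, a circuit and a corridor to the wired arc give $\langle\sigma_0\rangle\ge\kappa m(r)$.
\end{proof}

By independence and FKG, $\kappa\,\bar m(2|x|)^2\le\E\langle\sigma_0\sigma_x\rangle\le\bar m(|x|/4)^2$. This proves the third assertion of Theorem~\ref{main}. In the same way, the averaged magnetization at distance $n$ from the `$+$' boundary of a half-plane, the analogue of the quantity studied in \cite{CHM}, is $n^{-1/8+o(1)}$.

\subsection{The correlation length}
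Put $\tau=|\beta-\beta_c|$. By Lemma~\ref{conc}(i), $|\partial_\beta\bar c|\le Cn$ for a square of size $n$, also when a box in it is wired or deleted. At $n=CL(\beta)$, the averaged crossing probability differs from its critical value by at least $\kappa$. Hence $L(\beta)\ge\kappa/\tau$.

Fix $\eps>0$, and let $s$ lie between $\beta_c$ and $\beta$. By the same derivative bound, Corollary~\ref{hole} remains valid at $s$ as long as $n\tau$ is small. Insert it into \eqref{growth}. For a large fixed $K$, we get
\[
U_s(Kr)\ge\frac{\kappa K}{\log K}\,U_s(r)\ge K^{1-\eps}U_s(r)\qquad\text{for }r_1\le r\le\kappa/\tau.
\]
Above this range, use Proposition~\ref{rate}. For $\kappa/\tau\le n\le\kappa L(\beta)$, it follows that $U_s(n)\ge\kappa\tau^{-1+\eps}(n\tau)^a$.

On the other hand, the last claim of Proposition~\ref{rate} bounds $U_s(n)$ by $C\partial_s\bar c$ for a square. So $\int U_s(n)\,ds\le C$, and $(n\tau)^a\le C\tau^{-\eps}$. Therefore $L(\beta)=\tau^{-1+o(1)}$.

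For $\beta<\beta_c$, the Peierls argument gives $\xi\le CL(\beta)$. A chain of crossings at scale $\kappa L(\beta)$ gives $\xi\ge\kappa L(\beta)$. This proves the second assertion.

\subsection{The spontaneous magnetization}
Let $\beta>\beta_c$. Dual connections decay exponentially beyond $L=L(\beta)$. So, with averaged probability at least $\frac12$, some open circuit in $B_{2CL}\setminus B_{CL}$ is connected to infinity. Conditioning on the outermost such circuit gives
\[
M(\beta)\ge\tfrac12\,\bar m_{\beta_c}(2CL)=\tau^{1/8+o(1)}.
\]

For the upper bound, Proposition~\ref{rate} gives $\E w(e)\le C/d$ for an edge at distance $d$ from the boundary of an annulus. Hence $|\partial_\beta\bar\pi(r,Kr)|\le C_K\,r\log r$. The upper bound of Proposition~\ref{onearm} therefore persists at $\beta$ for $r_1\le r\le\tau^{-1+\eps}$. Multiplying over disjoint annuli, with $K$ large, we get $M(\beta)\le\tau^{1/8-\eps}$ for small $\tau$. This completes the proof of Theorem~\ref{main}.\qed

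\end{document}
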